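\documentclass{article}
\usepackage[total={5.6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newtheorem{questionletter}[theoremletter]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}

\title{\bf On the bounded generation of elementary groups over free rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
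We prove that the non-commutative universal lattices $E_n(\Z\langle x,y\rangle)$, $n\geq 3$, are not boundedly generated by elementary matrices. Thus bounded elementary generation can fail over a finitely generated ring, in every rank. More generally, although these groups are perfect and have property (T), every positive sentence that they satisfy holds in all abelian groups. They have infinite width with respect to every non-trivial word that is not surjective on $\Z$, they carry an infinite-dimensional space of quasimorphisms, and they are not uniformly flexibly stable in permutations.

The proofs transport the small cancellation approach to formal solutions from trees to matrices, by means of a determinant with values in a free group.
\end{abstract}

\tableofcontents

\section{Introduction}

Gaussian elimination, uniform perfectness and the vanishing of quasimorphisms all express, in different ways, that the elements of a linear group can be assembled from a bounded number of simple pieces.

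For a ring $R$, let $E_n(R)$ be the group generated by the elementary matrices $e_{ij}(r)$, where $i\neq j$ and $r\in R$. It has \emph{bounded elementary generation} if there is a number $L$ such that each of its elements can be written as
$$
e_{i_1j_1}(r_1)\,e_{i_2j_2}(r_2)\cdots e_{i_Lj_L}(r_L).
$$
For $n\geq 3$ this holds over rings of algebraic integers, by Carter and Keller \cite{CK}, and over $\mathbb F_q[x]$, by Nica \cite{Ni}. It fails over $\mathbb C[x]$, by van der Kallen \cite{vdK}; see also \cite{DV}. That counterexample relies on the infinite transcendence degree of $\mathbb C$.

Finitely generated rings became the central case with the work of Shalom \cite{Sh1}, who deduced Kazhdan's property (T) for $E_n(R)$, $n\geq 3$, from bounded elementary generation when $R$ is finitely generated and commutative. Kassabov \cite{Ka} extended the method to non-commutative rings. This raises the question of whether bounded elementary generation holds for $n\geq 3$ over every finitely generated ring. Equivalently, one asks whether it holds for the \emph{non-commutative universal lattices} $E_n(\Z\langle x_1,\dots,x_d\rangle)$. Property (T) was eventually obtained by other routes, by Shalom and Vaserstein in the commutative case \cite{Sh2} and by Ershov and Jaikin-Zapirain in general \cite{EJ}. To our knowledge the question itself remained unanswered, and no finitely generated counterexample was known for any $n\geq 3$.

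\bigskip

We answer it in the negative. In fact, the number of factors required grows linearly along a cyclic subgroup, even if arbitrary unipotent factors are allowed.

\begin{theoremletter}[Theorem \ref{t:main}]\label{A}
Let $R=k\langle x_1,\dots,x_d\rangle$ be a free associative algebra over a non-zero commutative ring $k$, with $d\geq 2$, and let $n\geq 2$. There are $g\in E_n(R)$ and $\lambda>0$ such that, for every $m\geq 1$, any factorisation of $g^m$ into unipotent matrices of $\GL_n(R)$ has at least $\lambda m$ factors. In particular, $E_n(R)$ does not have bounded elementary generation.
\end{theoremletter}

For $n\geq 3$ every elementary matrix is a commutator, so bounded elementary generation would force the group to satisfy a sentence of the form $\forall x\,\exists y_1\dots\exists y_{2L}\ x=[y_1,y_2]\cdots[y_{2L-1},y_{2L}]$. This sentence is \emph{positive}, that is, it involves no negation. Our second theorem excludes every positive sentence that is false in some abelian group.

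\begin{theoremletter}[Theorems \ref{t:formal} and \ref{t:main}]\label{B}
Let $R$ and $n$ be as in Theorem \ref{A}, and let $G$ be a subgroup of finite index in $E_n(R)$ or in $\GL_n(R)$. Every positive sentence satisfied by $G$ has a formal solution in a free abelian group. In particular, it is satisfied by all abelian groups.
\end{theoremletter}

The method has several other consequences. For a word $w$, write $e(w)$ for the greatest common divisor of its exponent sums. If $e(w)=1$, then every element of every group is a value of $w$.

\begin{corollaryletter}[Section \ref{s:applications} and Theorem \ref{t:main}]\label{C}
Let $G$ be as in Theorem \ref{B}.
\begin{enumerate}
\item Every non-trivial word $w$ with $e(w)\neq 1$ has infinite width in $G$.
\item The space of homogeneous quasimorphisms of $G$ modulo homomorphisms is infinite-dimensional.
\item $G$ is not uniformly flexibly stable in permutations.
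\end{enumerate}
\end{corollaryletter}

The classical groups of higher rank behave in the opposite way. For $n\geq 3$, the group $\SL_n(\Z)$ has no unbounded quasimorphisms \cite{BM} and is uniformly flexibly stable \cite{BC}. Even $\SL_n(\mathbb C[x])$ has no unbounded quasimorphisms for $n\geq 6$, by a theorem of Mimura \cite{Mi}.

\bigskip

Our starting point is the work of Casals-Ruiz, Garreta and de la Nuez Gonz\'alez \cite{CGN}. Extending a theorem of Merzlyakov \cite{Me}, they show that a group acting minimally and irreducibly on a tree with weak small cancellation elements has the positive theory of a free group; see \cite{AF} for acylindrically hyperbolic groups. Their mechanism is as follows. The universal variables are replaced by long elements whose subsegments can be recognised wherever they reappear. A system of equations produces a bounded number of branch points, so some subsegment is never cut. Following that subsegment through a solution yields a formal solution.

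A group with property (T) fixes a point in every tree, so this mechanism does not apply directly to $E_n(R)$. We restore it by representing $E_n(R)$ over a skew field of series on a free group $F$, and taking the leading terms of the pivots in Gaussian elimination. Their product is an element of $F$, and it is multiplicative up to a bounded number of commutators. Each commutator creates only boundedly many branch points in the Cayley tree of $F$. This gives the following statement.

\begin{theoremletter}[Theorem \ref{t:Phi}]\label{D}
Let $D$ be a Malcev--Neumann skew field of the free group $F$ of rank two. There is a map $\Phi\colon \GL_N(D)\to\bigoplus_{j\geq 0}\Z$ which, on $\diag(g,1,\dots,1)$ with $g\in F$, counts the occurrences in $g$ of an infinite family of non-overlapping words, and which satisfies
$$
\|\Phi(AB)-\Phi(A)-\Phi(B)\|_1\leq 12N^2+6\qquad\text{for all } A,B.
$$
\end{theoremletter}

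Several ingredients have a history. Our determinant is a lift of that of Dieudonn\'e \cite{Di}. Gvozdevsky \cite{Gv} has compared commutator length in $\GL_N(D)$ with commutator length in $D^\times$, and Proposition \ref{p:det} is an estimate of the same kind. The failure of bounded generation needs little more than such an estimate and the leading term map, although we have not found this observation in the literature. Counting subwords goes back to Rhemtulla \cite{Rh} and Brooks \cite{Br}; see \cite{HS} for non-overlapping families and \cite{BBF} for verbal width in acylindrically hyperbolic groups. Theorem \ref{B} and parts 1 and 3 of Corollary \ref{C} use the whole family of words at once, with the pigeonhole argument described above.

Non-commutativity is essential to our proofs, and they say nothing about the following older problem.

\begin{questionletter}[cf. \cite{vdK,Sh1}]
Does $\SL_3(\Z[x])$ have bounded elementary generation?
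\end{questionletter}

Further problems are collected in Section \ref{s:questions}.

\section{Preliminary results on matrices over skew fields}\label{s:prelim}

Here we set up notation and recall the facts about skew fields that will be needed. Rings are associative and unital, and $F$ always denotes the free group on $a$ and $b$.

\subsubsection*{Commutators}

We put $[g,h]=ghg^{-1}h^{-1}$. For $g,h\in F$ we write $g\approx_k h$ if $gh^{-1}$ is a product of at most $k$ commutators. Inverses and conjugates of commutators are commutators. Hence $\approx_k$ is symmetric and invariant under multiplication on either side, and $g\approx_k h\approx_l f$ implies $g\approx_{k+l}f$. Note also that $gh\approx_1 hg$.

\subsubsection*{Series}

Fix a field $K$ and a total order on $F$ that is invariant under left and right multiplication. It is classical that such orders exist.

\begin{thm}[Malcev \cite{Ma}, Neumann \cite{Ne}]
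The formal sums $\sum_{g\in F}k_g\,g$, with $k_g\in K$ and well-ordered support, form a skew field $D$ containing the group algebra $K[F]$. The map $\nu\colon D^\times\to F$ that sends a series to the least element of its support is a group homomorphism.
\end{thm}

Clearly $\nu(-d)=\nu(d)$, and $\nu(g)=g$ for $g\in F$. We embed $F$ in $\GL_N(D)$ by
$$
\iota(g)=\diag(g,1,\dots,1).
$$

\subsubsection*{The Bruhat form}

Let $U\leq\GL_N(D)$ be the group of upper unitriangular matrices. Every unipotent matrix $A$ is conjugate into $U$: choose a basis adapted to the kernels of the powers of $A-1$.

A \emph{monomial} matrix has the form $M=\sum_i d_iE_{i,\sigma(i)}$, where $\sigma$ is a permutation, $d_i\in D^\times$ and the $E_{ij}$ are the matrix units. A direct computation gives
\begin{equation}\label{e:pass}
e_{kl}(t)\,M=M\,e_{\sigma(k)\sigma(l)}(d_k^{-1}td_l).
\end{equation}

\begin{lemma}\label{l:bruhat}
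Every $A\in\GL_N(D)$ lies in $UMU$ for a unique monomial matrix $M$.
\end{lemma}

\begin{proof}
Take the leftmost non-zero entry of the last row. Clear the entries to its right by multiplying by $U$ on the right, and the entries above it by multiplying by $U$ on the left. Repeating this with the preceding rows produces a monomial matrix.

For uniqueness, suppose that $uM=M'u'$ with $u,u'\in U$, and let $M'$ have data $\sigma',d_i'$. Row $i$ of $uM$ has the entry $d_i$ in column $\sigma(i)$. The first non-zero entry in row $i$ of $M'u'$ is $d_i'$, in column $\sigma'(i)$. So $\sigma(i)\geq\sigma'(i)$ for all $i$. This forces $\sigma=\sigma'$, and then $d_i=d_i'$.
\end{proof}

We call $M$ the \emph{monomial part} of $A$.

\section{Small cancellation markers in the free group}\label{s:markers}

This section takes place in $F$. We introduce words that play the role of the recognisable subsegments of \cite{CGN}, and we check that a branch point can cut only boundedly many of them. We then show that any non-trivial normal subgroup contains elements that carry a prescribed collection of these words.

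\begin{definition}
The \emph{markers} are the words $m_j=a^2(ba)^jb^2$, for $j\geq 0$. An \emph{occurrence} of $m_j^{\pm1}$ in $g\in F$ is a block of consecutive letters of the reduced word of $g$ that spells $m_j^{\pm1}$.
\end{definition}

\begin{lemma}\label{l:overlap}
Two occurrences of markers or of their inverses in $g$ that share a letter coincide.
\end{lemma}

\begin{proof}
All letters of a marker are positive, so after possibly inverting $g$ we may assume that both are occurrences of markers. In a marker, $a^2$ appears only at the beginning and $b^2$ only at the end.

One of the two occurrences has its first letter inside the other. This letter is $a$, so it is not the last letter of the other occurrence. Hence the initial $a^2$ of the first lies in the second, and the two start at the same place. The shorter one ends with $b^2$, so they also end at the same place.
\end{proof}

Let $c_j(g)$ be the number of occurrences of $m_j$ in $g$ minus the number of occurrences of $m_j^{-1}$. Put
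$$
c(g)=(c_j(g))_{j\geq0}\in\bigoplus_{j\geq 0}\Z .
$$
We write $\varepsilon_j$ for the standard basis vectors and $\|\cdot\|$ for the $\ell^1$-norm. Clearly $c(g^{-1})=-c(g)$.

\begin{lemma}\label{l:branch}
Let $g,h\in F$.
\begin{enumerate}
\item Suppose that there is no cancellation in $gh$. Then $c(gh)-c(g)-c(h)$ equals $\pm\varepsilon_j$ if an occurrence of $m_j^{\pm1}$ meets both factors, and is $0$ if there is no such occurrence. In particular, it is $0$ if the two letters at the junction have opposite signs.
\item In general, $\|c(gh)-c(g)-c(h)\|\leq 3$.
\item If $g\approx_k h$, then $\|c(g)-c(h)\|\leq 12k+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:overlap}, at most one occurrence meets both factors. This proves 1.

For 2, write $g=pq$, $h=q^{-1}r$ and $gh=pr$ without cancellation, and apply 1 to these three products. Geometrically, the three junctions are the branch point of the tripod spanned by $1$, $g$ and $gh$ in the Cayley tree.

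Three applications of 2 show that $\|c(z)\|\leq 9$ for a commutator $z$. Hence $\|c(z)\|\leq 12k$ if $z$ is a product of at most $k$ commutators. Applying 2 to $g=zh$ gives 3.
\end{proof}

\begin{prop}\label{p:normal}
Let $V$ be a non-trivial normal subgroup of $F$. There are $j_0$ and elements $h_j\in V$, for $j\geq j_0$, such that
$$
c_j(h_{j_1}h_{j_2}\cdots h_{j_k})=\#\{i : j_i=j\}
$$
for all $k\geq 1$ and all $j,j_1,\dots,j_k\geq j_0$.
\end{prop}

\begin{proof}
Take a cyclically reduced $v_0\in V\setminus\{1\}$. For any letter $x\in\{a^{\pm1},b^{\pm1}\}$ there is a letter $y$ such that $xyv_0y^{-1}x^{-1}$ is reduced, because at most three of the four letters are excluded. Multiply the word obtained for $x=b$ by the word obtained for $x=a^{-1}$. The result is an element $v\in V$ whose reduced word begins with $b$ and ends with $a$.

Let $n_j=a^2(ba)^jb$, so that $m_j=n_jb$, and put
$$
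h_j=(n_jv)\cdot n_j^{-1}\cdot(bv)\cdot b^{-1}\in V .
$$
In a product $h_{j_1}\cdots h_{j_k}$, the junctions between the displayed factors are of the forms $a\cdot b^{-1}$, $a^{-1}\cdot b$ and $b^{-1}\cdot a$. There is no cancellation at these junctions, and the signs are opposite. By Lemma \ref{l:branch}, $c$ is therefore additive over the factors.

We have $c(n_j)=0$, since $n_j$ does not contain $b^2$, and $c(b^{-1})=0$. As $v$ begins with $b$, an occurrence of $m_j$ meets both factors of $n_jv$, so $c(n_jv)=\varepsilon_j+c(v)$. Neither a marker nor its inverse begins with $b$, so $c(bv)=c(v)$. Thus
$$
c(h_{j_1}\cdots h_{j_k})=\varepsilon_{j_1}+\dots+\varepsilon_{j_k}+2k\,c(v).
$$
It remains to take for $j_0$ the length of $v$, since then $c_j(v)=0$ for $j\geq j_0$.
\end{proof}

\section{Determinants and formal solutions}\label{s:formal}

We now carry the markers over to matrices. There are two steps. First we define a determinant with values in $F$ and bound its failure to be multiplicative. Then we use it to read a formal solution from an actual one.

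\begin{definition}
Let $A\in\GL_N(D)$ have monomial part $\sum_i d_iE_{i,\sigma(i)}$. We put
$$
\delta(A)=\nu(d_1)\,\nu(d_2)\cdots\nu(d_N)\in F .
$$
\end{definition}

By construction, $\delta(uAu')=\delta(A)$ for $u,u'\in U$. Moreover, $\delta$ is trivial on $U$, and $\delta(\iota(g))=g$ for $g\in F$.

\begin{prop}\label{p:det}
For all $A,B\in\GL_N(D)$ we have $\delta(AB)\approx_{N^2}\delta(A)\delta(B)$.
\end{prop}

\begin{proof}
Write $B=uMu'$ with $u,u'\in U$ and $M=\sum_i d_iE_{i,\sigma(i)}$. We begin with two special cases.

\medskip
\noindent\emph{Step 1. If $H=\diag(t_1,\dots,t_N)$, then $\delta(HB)\approx_{N-1}\delta(H)\delta(B)$.}

Since $H$ normalises $U$, the monomial part of $HB$ is $HM$. So
$$
\delta(HB)=\nu(t_1)\nu(d_1)\,\nu(t_2)\nu(d_2)\cdots\nu(t_N)\nu(d_N).
$$
For $i=2,\dots,N$ in turn, move $\nu(t_i)$ to the left past $\nu(d_1)\cdots\nu(d_{i-1})$. Each move costs one commutator, and the result is $\delta(H)\delta(B)$.

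\medskip
\noindent\emph{Step 2. If $S$ is the permutation matrix exchanging $i$ and $i+1$, then $\delta(SB)\approx_1\delta(B)$.}

Write $u=u_0\,e_{i,i+1}(t)$, where $u_0\in U$ has zero in position $(i,i+1)$. Then $Su_0S^{-1}\in U$, so $SB$ has the same monomial part as $S\,e_{i,i+1}(t)\,M$.

Suppose first that $t=0$ or $\sigma(i)<\sigma(i+1)$. By \eqref{e:pass}, $e_{i,i+1}(t)M\in MU$, so the monomial part is $SM$. In the product defining $\delta$, the adjacent factors $\nu(d_i)$ and $\nu(d_{i+1})$ are exchanged. This costs one commutator.

Suppose now that $t\neq0$ and $\sigma(i)>\sigma(i+1)$. In rows and columns $i,i+1$ we have
$$
S\,e_{i,i+1}(t)=
\begin{pmatrix}0&1\\1&t\end{pmatrix}=
\begin{pmatrix}1&t^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}-t^{-1}&0\\0&t\end{pmatrix}
\begin{pmatrix}1&0\\t^{-1}&1\end{pmatrix}.
$$
The first factor lies in $U$, and $e_{i+1,i}(t^{-1})M\in MU$ by \eqref{e:pass}. So the monomial part is obtained from $M$ by replacing $d_i$ and $d_{i+1}$ with $-t^{-1}d_i$ and $td_{i+1}$. In the product defining $\delta$, the factor $\nu(d_i)$ is replaced by $\nu(t)^{-1}\nu(d_i)\nu(t)$. Again this costs one commutator.

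\medskip
For a general $A$, write $A=u_1HWu_2$ with $u_1,u_2\in U$, with $H$ diagonal and with $W$ a permutation matrix. Then $\delta(A)=\delta(H)$, and $W$ is a product of at most $N(N-1)/2$ matrices as in Step 2. Hence
$$
\delta(AB)=\delta(HWu_2B)\approx_{N-1}\delta(H)\,\delta(Wu_2B)\approx_{N(N-1)/2}\delta(H)\,\delta(u_2B)=\delta(A)\delta(B).
$$
The total number of commutators is at most $N^2$.
\end{proof}

From now on we write $\Phi=c\circ\delta$, with coordinates $\Phi_j$, and $C=12N^2+6$.

\begin{thm}\label{t:Phi}
We have $\Phi(\iota(g))=c(g)$ for $g\in F$, and $\Phi$ vanishes on $U$. Moreover:
\begin{enumerate}
\item $\|\Phi(AB)-\Phi(A)-\Phi(B)\|\leq C$ for all $A,B\in\GL_N(D)$;
\item if $w(z_1,\dots,z_k)$ is a word of length $\ell$ with exponent sums $s_1,\dots,s_k$, then
$$
\Big\|\Phi\big(w(A_1,\dots,A_k)\big)-\sum_i s_i\,\Phi(A_i)\Big\|\leq 2\ell C;
$$
\item $\|\Phi(A)\|\leq 3C$ for every unipotent $A$.
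\end{enumerate}
\end{thm}

\begin{proof}
The first sentence is immediate. Item 1 follows from Proposition \ref{p:det} and from parts 3 and 2 of Lemma \ref{l:branch}. Since $\Phi(1)=0$, it gives $\|\Phi(A)+\Phi(A^{-1})\|\leq C$. Item 2 follows, because there are fewer than $\ell$ multiplications and at most $\ell$ inversions. Similarly, $\|\Phi(BAB^{-1})-\Phi(A)\|\leq 3C$. This proves Item 3, as unipotent matrices are conjugate into $U$.
\end{proof}

The following definition describes the groups to which the theorem can be applied.

\begin{definition}\label{d:rich}
Let $\rho\colon G\to\GL_N(D)$ be a homomorphism. A subgroup $H\leq G$ is \emph{rich} (for $\rho$) if $\rho(H)$ contains $\iota(V)$ for some non-trivial normal subgroup $V$ of $F$. The group $G$ is \emph{rich} if it is a rich subgroup of itself for some choice of $K$, $N$ and $\rho$.
\end{definition}

When $\rho$ is fixed, we write $\Phi(g)$ for $\Phi(\rho(g))$.

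\begin{lemma}\label{l:rich}
Let $H\leq G$ be a rich subgroup.
\begin{enumerate}
\item The verbal subgroup $w(H)$ is rich for every non-trivial word $w$. So is every subgroup of finite index in $H$.
\item There are $j_0$ and $t_j\in H$, for $j\geq j_0$, such that $\Phi_j(t_{j_1}\cdots t_{j_k})=\#\{i:j_i=j\}$ for all $j,j_1,\dots,j_k\geq j_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\iota(V)\subseteq\rho(H)$. The group $V$ is non-abelian and free, so $w(V)\neq1$. The subgroup $w(V)$ is normal in $F$, and $\iota(w(V))\subseteq\rho(w(H))$. A subgroup of finite index in $H$ contains $w(H)$ for some $w=x^m$ with $m\geq1$. This proves 1. For 2, choose $t_j$ with $\rho(t_j)=\iota(h_j)$, where $h_j$ is given by Proposition \ref{p:normal}.
\end{proof}

After adding dummy variables, any positive sentence in the language of groups can be written as
\begin{equation}\label{e:sentence}
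\forall x_1\exists y_1\cdots\forall x_r\exists y_r\ \bigvee_{s}\ \Sigma_s(x_1,y_1,\dots,x_r,y_r)=1,
\end{equation}
where the $x_i$ and $y_i$ are single variables and each of the finitely many $\Sigma_s$ is a finite set of words.

\begin{definition}
Let $\mathcal A$ be the free abelian group on $x_1,\dots,x_r$. An \emph{abelian formal solution} of \eqref{e:sentence} consists of an index $s$ and elements $\alpha_l\in\langle x_1,\dots,x_l\rangle\leq\mathcal A$, for $1\leq l\leq r$, such that the substitution $y_l\mapsto\alpha_l$ sends every word of $\Sigma_s$ to zero in $\mathcal A$.
\end{definition}

A sentence with an abelian formal solution holds in every abelian group. With a view to verbal width, we allow the universal variables to range over a subgroup.

\begin{thm}\label{t:formal}
Let $H$ be a rich subgroup of $G$. Suppose that \eqref{e:sentence} is true when the $x_i$ range over $H$ and the $y_i$ range over $G$. Then it has an abelian formal solution.
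\end{thm}

\begin{proof}
Let $L$ be the sum of the lengths of all the words in all the $\Sigma_s$, and fix an integer $k>2LC$. Take $j_0$ and $t_j\in H$ from Lemma \ref{l:rich}.

We choose values $p_i\in H$ for $x_i$ and $q_i\in G$ for $y_i$ by induction on $i$. Pick a set $J_i$ of $k$ integers, all at least $j_0$, that is disjoint from $J_1,\dots,J_{i-1}$ and from the finite supports of $\Phi(q_1),\dots,\Phi(q_{i-1})$. Put $p_i=\prod_{j\in J_i}t_j$, and let $q_i$ be a witness provided by the sentence. For $j\in J_i$ we then have
\begin{equation}\label{e:choice}
\Phi_j(p_i)=1,\qquad \Phi_j(p_l)=0\ \ (l\neq i),\qquad \Phi_j(q_l)=0\ \ (l<i).
\end{equation}

At the end, $\Sigma_s(p_1,q_1,\dots,p_r,q_r)=1$ holds for some $s$. For $w\in\Sigma_s$, let $\xi_l(w)$ and $\eta_l(w)$ be the exponent sums of $x_l$ and $y_l$ in $w$, and consider the integer vector
$$
z(w)=\sum_l\xi_l(w)\,\Phi(p_l)+\sum_l\eta_l(w)\,\Phi(q_l).
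$$
By Theorem \ref{t:Phi}, $\|z(w)\|\leq 2|w|C$. Call an index $j$ \emph{cut} if $z(w)_j\neq0$ for some $w\in\Sigma_s$. At most $2LC<k$ indices are cut, so each $J_i$ contains an index $j_i$ that is not cut. Define
$$
\alpha_l=\sum_{i=1}^r\Phi_{j_i}(q_l)\,x_i\in\mathcal A .
$$
By \eqref{e:choice}, $\alpha_l$ involves only $x_1,\dots,x_l$. After the substitution $y_l\mapsto\alpha_l$, the coefficient of $x_i$ in a word $w\in\Sigma_s$ is
$$
\xi_i(w)+\sum_l\eta_l(w)\,\Phi_{j_i}(q_l).
$$
By \eqref{e:choice} again, this equals $z(w)_{j_i}$, which is zero.
\end{proof}

\section{Applications of the markers}\label{s:applications}

We draw four conclusions from the previous section. The first concerns explicit matrices, and the other three hold in every rich group.

\subsection{Products of unipotent matrices}

\begin{thm}\label{t:unipotent}
Let $m\geq1$. If $\iota([a^2,b^2]^m)$ is a product of $L$ unipotent matrices in $\GL_N(D)$, then $L\geq m/(48N^2+24)$.
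\end{thm}

\begin{proof}
We have $[a^2,b^2]=m_0\cdot a^{-2}b^{-2}$ and $c(a^{-2}b^{-2})=0$. In the $m$-th power there is no cancellation, and the signs at all the junctions are opposite. So $c([a^2,b^2]^m)=m\varepsilon_0$ by Lemma \ref{l:branch}. On the other hand, Theorem \ref{t:Phi} shows that $\|\Phi\|\leq 3CL+C(L-1)$ on a product of $L$ unipotent matrices. Hence $m\leq 4CL$.
\end{proof}

\subsection{Verbal width}

A word $w$ has \emph{finite width} in $G$ if, for some $k$, every element of $w(G)$ is a product of $k$ values of $w^{\pm1}$.

\begin{thm}\label{t:width}
If $G$ is rich, then every non-trivial word $w$ with $e(w)\neq1$ has infinite width in $G$.
\end{thm}

\begin{proof}
Suppose that $w$ has width at most $k$. Then the sentence
$$
\forall x\,\exists \bar y_1\dots\exists \bar y_k\ \bigvee_{\epsilon_1,\dots,\epsilon_k=\pm1}\ x=w(\bar y_1)^{\epsilon_1}\cdots w(\bar y_k)^{\epsilon_k}
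$$
is true when $x$ ranges over $w(G)$, which is rich by Lemma \ref{l:rich}. By Theorem \ref{t:formal} it has an abelian formal solution. So the basis element $x$ of a free abelian group is a multiple of $e(w)$, and therefore $e(w)=1$.
\end{proof}

\subsection{Quasimorphisms}

A \emph{quasimorphism} is a map $f\colon G\to\mathbb R$ for which $|f(gh)-f(g)-f(h)|$ is bounded. Its homogenisation $\bar f(g)=\lim_m f(g^m)/m$ is again a quasimorphism; see \cite[Section 2.2]{Cal}.

\begin{thm}\label{t:qm}
If $G$ is rich, then $\ell^\infty$ embeds linearly in the space of homogeneous quasimorphisms of $G$ modulo homomorphisms.
\end{thm}

\begin{proof}
Apply Lemma \ref{l:rich} to the rich subgroup $[G,G]$, obtaining $j_0$ and $t_j\in[G,G]$. For a bounded real sequence $\beta=(\beta_j)_{j\geq j_0}$, put $f_\beta=\sum_{j\geq j_0}\beta_j\Phi_j$. By Theorem \ref{t:Phi} this is a quasimorphism, of defect at most $C\|\beta\|_\infty$. Since $f_\beta(t_j^m)=m\beta_j$, we have $\bar f_\beta(t_j)=\beta_j$. Homomorphisms to $\mathbb R$ vanish on $[G,G]$, so $\bar f_\beta$ is a homomorphism only if $\beta=0$.
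\end{proof}

\subsection{Uniform stability}

For finite sets $X\subseteq Y$ and permutations $\sigma\in\Sym(X)$, $\tau\in\Sym(Y)$, put
$$
d(\sigma,\tau)=\frac{|\{x\in X:\sigma x\neq\tau x\}|+|Y\setminus X|}{|Y|}.
$$
The \emph{defect} of a map $f\colon G\to\Sym(X)$ is $\sup_{g,h}d(f(gh),f(g)f(h))$. Following \cite{BC}, the group $G$ is \emph{uniformly flexibly stable} if the following holds for every $\epsilon>0$: for each such map $f$ of sufficiently small defect, there are a finite set $Y\supseteq X$ and a homomorphism $\pi\colon G\to\Sym(Y)$ with $d(f(g),\pi(g))\leq\epsilon$ for all $g$.

\begin{thm}\label{t:stability}
A rich group is not uniformly flexibly stable.
\end{thm}

\begin{proof}
Take $j_0$ and $t_j\in[G,G]$ as in the previous proof, and let $J$ be a set of $k$ integers, all at least $j_0$. On $X=J\times\Z/2$ define
$$
f(g)(j,s)=(j,\,s+\Phi_j(g)).
$$
By Theorem \ref{t:Phi}, the defect of $f$ is at most $C/k$. Suppose that a homomorphism $\pi\colon G\to\Sym(Y)$ satisfies $d(f(g),\pi(g))\leq\epsilon$ for all $g$. We show that $\epsilon\geq 1/13$. As $k$ is arbitrary, this proves the theorem.

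Let $M=|Y|$, and extend each $f(g)$ by the identity on $Y\setminus X$. Then $|X|\geq(1-\epsilon)M$, and $f(g)$ differs from $\pi(g)$ on at most $\epsilon M$ points. The permutations $f(g)$ commute with one another. Hence every commutator in the finite group $P=\pi(G)$ fixes at least $(1-4\epsilon)M$ points.

By Frobenius' formula, an irreducible character $\chi$ of $P$ has average value $1/\chi(1)$ on $[g,h]$, for $g,h\in P$. Let $t$ be the number of orbits of $[P,P]$ on $Y$. It is also the total multiplicity of the linear characters in the permutation character. Averaging the number of fixed points of a commutator gives
$$
(1-4\epsilon)M\leq t+\tfrac14(M-t),
$$
so $M-t\leq 16\epsilon M/3$. The number of points moved by $[P,P]$ is at most $2(M-t)\leq 11\epsilon M$.

Now let $g=\prod_{j\in J}t_j\in[G,G]$. The permutation $f(g)$ moves every point of $X$, while $\pi(g)$ moves at most $11\epsilon M$ points. Therefore $1-\epsilon\leq 11\epsilon+\epsilon$, as required.
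\end{proof}

\section{Examples of rich groups}\label{s:examples}

It remains to check that the groups of the introduction are rich. The following statement contains Theorem \ref{A}. Together with Theorems \ref{t:formal}, \ref{t:width}, \ref{t:qm} and \ref{t:stability}, it gives Theorem \ref{B} and Corollary \ref{C}.

\begin{thm}\label{t:main}
Let $n\geq2$, and let $R$ be a ring that maps onto $M_e(K[F])$ for some field $K$ and some $e\geq1$. Then every subgroup of finite index in $E_n(R)$ or in $\GL_n(R)$ is rich. Moreover, there is $g\in E_n(R)$ such that any factorisation of $g^m$ into unipotent matrices of $\GL_n(R)$ has at least $m/(48n^2e^2+24)$ factors.

The hypothesis holds with $e=5$ for $R=k\langle x_1,\dots,x_d\rangle$, where $d\geq2$ and $k$ is any non-zero commutative ring.
\end{thm}

\begin{proof}
Put $N=ne$. The given surjection induces a homomorphism $\rho\colon\GL_n(R)\to\GL_N(K[F])\leq\GL_N(D)$. If $i$ and $j$ belong to different blocks of size $e$, then $\rho(E_n(R))$ contains $e_{ij}(s)$ for all $s\in K[F]$. If $i\neq j$ belong to the same block, choose $l$ in another block and use $e_{ij}(s)=[e_{il}(s),e_{lj}(1)]$. Thus $\rho(E_n(R))$ contains $E_N(K[F])$.

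For $g,h\in F$, the Whitehead identities read
\begin{align*}
\diag(g,g^{-1})&=e_{12}(g)\,e_{21}(-g^{-1})\,e_{12}(g)\,e_{12}(-1)\,e_{21}(1)\,e_{12}(-1),\\
\diag([g,h],1)&=\diag(g,g^{-1})\,\diag(h,h^{-1})\,\diag((hg)^{-1},hg).
\end{align*}
They show that $\iota([F,F])\subseteq\rho(E_n(R))$. So $E_n(R)$ and $\GL_n(R)$ are rich, and by Lemma \ref{l:rich} so are their subgroups of finite index. Choose $g\in E_n(R)$ with $\rho(g)=\iota([a^2,b^2])$. Since $\rho$ comes from a ring homomorphism, it preserves unipotence, and Theorem \ref{t:unipotent} gives the lower bound.

For the last assertion, let $K$ be the quotient of $k$ by a maximal ideal. It suffices to generate the $K$-algebra $M_5(K[F])$ by two elements. Index rows and columns by $0,\dots,4$, let $(s_0,\dots,s_4)=(a,a^{-1},b,b^{-1},1)$, and put
$$
x=\sum_{i=0}^{3}E_{i+1,i},\qquad y=\sum_{i=0}^{4}s_iE_{0i}.
$$
Let $\mathcal B$ be the subalgebra that they generate. We have $yx^l=\sum_{i\leq 4-l}s_{i+l}E_{0i}$. In particular, $\mathcal B$ contains $yx^4=E_{00}$, and hence also $x^iE_{00}=E_{i0}$ and $yx^lE_{00}=s_lE_{00}$. So it contains $K[F]E_{00}$. Next,
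$$
yx^{4-j}=E_{0j}+\sum_{i<j}s_{i+4-j}E_{0i},
$$
and induction on $j$ shows that $E_{0j}\in\mathcal B$ for all $j$. Therefore $\mathcal B$ contains $E_{i0}\cdot K[F]E_{00}\cdot E_{0j}$ for all $i,j$, and is the whole matrix algebra.
\end{proof}

\paragraph{Group rings}
The theorem applies with $e=1$ to $\Z[\Gamma]$ whenever $\Gamma$ maps onto $F$. This covers fundamental groups of closed orientable surfaces of genus at least two and non-abelian right-angled Artin groups. For instance, in $E_3(\Z[F])$ the matrix $\diag([a^2,b^2]^m,1,1)$ is not a product of fewer than $m/456$ elementary matrices.

\paragraph{Steinberg groups}
A group that maps onto a rich group is rich. So the Steinberg groups $\St_n(\Z\langle x,y\rangle)$ are rich for $n\geq3$. They have property (T) by \cite{EJ}, and they are finitely presented for $n\geq4$ by \cite{KM}. Hence the conclusions of Theorem \ref{B} and Corollary \ref{C} hold for these finitely presented Kazhdan groups.

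\section{Questions}\label{s:questions}

\subsection{Smaller rings}

The rings in Theorem \ref{t:main} are far from Noetherian. Between them and the commutative rings lie, for example, the integral group rings of polycyclic groups.

\begin{question}
Is there a finitely generated Noetherian ring $R$ such that $E_n(R)$ does not have bounded elementary generation for some $n\geq3$?
\end{question}

\subsection{Non-abelian formal solutions}

In \cite{CGN}, the order in which the recognisable subsegments appear along a geodesic is preserved, and this yields formal solutions in a free group. Our determinant forgets that order, which is why Theorem \ref{B} only produces abelian ones.

\begin{question}
For $n\geq3$, does $E_n(\Z\langle x,y\rangle)$ have the same positive theory as a non-abelian free group?
\end{question}

\subsection{Other group rings}

We used the order on $F$ to construct $D$ and $\nu$. The counting of markers does not need it.

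\begin{question}
Let $\Gamma$ be acylindrically hyperbolic, or let it act on a tree with weak small cancellation elements. Does bounded elementary generation fail for $E_n(\Z[\Gamma])$ for every $n\geq3$?
\end{question}

\begin{thebibliography}{CGN}

\bibitem[AF]{AF} S. Andr\'e and J. Fruchter, Formal solutions and the first-order theory of acylindrically hyperbolic groups, \emph{J. Lond. Math. Soc.} 105 (2022).

\bibitem[BC]{BC} O. Becker and M. Chapman, Stability of approximate group actions: uniform and probabilistic, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, The verbal width of acylindrically hyperbolic groups is infinite, \emph{Algebr. Geom. Topol.} 19 (2019).

\bibitem[Br]{Br} R. Brooks, Some remarks on bounded cohomology, in \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97, 1981.

\bibitem[BM]{BM} M. Burger and N. Monod, Bounded cohomology of lattices in higher rank Lie groups, \emph{J. Eur. Math. Soc.} 1 (1999).

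\bibitem[Cal]{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem[CK]{CK} D. Carter and G. Keller, Bounded elementary generation of $\SL_n(\mathcal O)$, \emph{Amer. J. Math.} 105 (1983).

\bibitem[CGN]{CGN} M. Casals-Ruiz, A. Garreta and J. de la Nuez Gonz\'alez, On the positive theory of groups acting on trees, arXiv preprint, 2019.

\bibitem[DV]{DV} R. K. Dennis and L. N. Vaserstein, On a question of M. Newman on the number of commutators, \emph{J. Algebra} 118 (1988).

\bibitem[Di]{Di} J. Dieudonn\'e, Les d\'eterminants sur un corps non commutatif, \emph{Bull. Soc. Math. France} 71 (1943).

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010).

\bibitem[Gv]{Gv} P. Gvozdevsky, Commutator lengths in general linear group over a skew-field, \emph{J. Math. Sci.} (2022).

\bibitem[HS]{HS} T. Hartnick and P. Schweitzer, On quasioutomorphism groups of free groups and their transitivity properties, arXiv:1403.2786.

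\bibitem[vdK]{vdK} W. van der Kallen, $\SL_3(\mathbb C[X])$ does not have bounded word length, in \emph{Algebraic K-theory}, Lecture Notes in Math. 966, 1982.

\bibitem[Ka]{Ka} M. Kassabov, Universal lattices and unbounded rank expanders, \emph{Invent. Math.} 170 (2007).

\bibitem[KM]{KM} S. Krsti\'c and J. McCool, Presenting $\GL_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra} 141 (1999).

\bibitem[Ma]{Ma} A. I. Malcev, On the embedding of group algebras in division algebras, \emph{Dokl. Akad. Nauk SSSR} 60 (1948).

\bibitem[Me]{Me} Yu. I. Merzlyakov, Positive formulae on free groups, \emph{Algebra i Logika} 5 (1966).

\bibitem[Mi]{Mi} M. Mimura, On quasi-homomorphisms and commutators in the special linear group over a Euclidean ring, \emph{Int. Math. Res. Not.} (2010).

\bibitem[Ne]{Ne} B. H. Neumann, On ordered division rings, \emph{Trans. Amer. Math. Soc.} 66 (1949).

\bibitem[Ni]{Ni} B. Nica, On bounded elementary generation for $\SL_n$ over polynomial rings, \emph{Israel J. Math.} 225 (2018).

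\bibitem[Rh]{Rh} A. H. Rhemtulla, A problem of bounded expressibility in free products, \emph{Proc. Cambridge Philos. Soc.} 64 (1968).

\bibitem[Sh1]{Sh1} Y. Shalom, Bounded generation and Kazhdan's property (T), \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 90 (1999).

\bibitem[Sh2]{Sh2} Y. Shalom, The algebraization of Kazhdan's property (T), in \emph{Proceedings of the International Congress of Mathematicians}, Vol. II, 2006.

\end{thebibliography}

\end{document}
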